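\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\gr}{\Gamma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\Fol}{\textrm{\upshape F\o l}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{\textbf{Growth of contracting branch groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Gap Conjecture of R.~Grigorchuk predicts that a group of superpolynomial growth cannot grow more slowly than
$\exp(\sqrt n)$. We prove that every finitely generated contracting self-replicating branch group grows faster than
$\exp(n^{\alpha})$ for all $\alpha<2/3$. This follows from the lower bound $n^{1/2-o(1)}$ on the entropy of every
non-degenerate symmetric random walk on such a group, in which the exponent $1/2$ is sharp. For contracting
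self-replicating groups that are only weakly branch we prove the Gap Conjecture, together with its versions for the
F\o lner function and the return probability.\\

\noindent \textbf{Mathematics Subject Classification 2020}: 20F69, 20E08, 20F65, 60B15

\vspace{0.1cm}\noindent \textbf{Keywords}: automaton group, branch group, Gap Conjecture, entropy, Schreier graph.
\end{abstract}

\section{Introduction}

The growth function $\gamma(n)$ of a finitely generated group counts the elements of word length at most $n$.
R.~Grigorchuk \cite{gri:degrees} discovered that it can lie strictly between polynomial and exponential. How slow a
superpolynomial growth function can be is still unknown. His Gap Conjecture \cite{gri:gap} says that a group growing more
slowly than $\exp(\sqrt n)$ is virtually nilpotent. There are parallel conjectures for the F\o lner function and for the
return probability of a random walk, with thresholds $\exp(n)$ and $\exp(-n^{1/3})$ (see \cite{gri:survey}).

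The Gap Conjecture is known for residually nilpotent groups \cite{gri:hilbert,lub_mann}, where it comes from a dimension
count in a graded algebra. The general results beyond this class have smaller exponents: for residually soluble groups
the exponent $1/6$ of J.~Wilson \cite{wilson} was raised to $1/4$ in \cite{eb_maini}, and for groups acting faithfully on
rooted trees of bounded degree some positive exponent was obtained in \cite{emst}. The conjecture reduces to
just-infinite groups \cite{gri:gap}, and branch groups form one of the three types of these.

The classical groups of intermediate growth are generated by automata, and they are contracting, self-replicating and
(weakly) branch. Lower bounds on their growth have been found one family at a time. For spinal groups see
\cite{bar_sunik,branch}. For the Fabrykowski--Gupta group the exponent $\log3/\log6\approx0.613$ was obtained in
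\cite{bar_pochon}. For the first Grigorchuk group the known exponents stayed below $0.53$ until A.~Erschler and T.~Zheng
\cite{ersch_zheng} showed that the upper exponent $0.7674\ldots$ of L.~Bartholdi \cite{bar:upper} is the true one. Our
main result is a bound for the whole class. It does not depend on the alphabet or on the automaton, and it is larger than
the conjectured one.

\begin{theorem}\label{theorem_growth}
Let $G$ be a finitely generated contracting self-replicating group, which is branch or weakly regular branch. Then for
every $\alpha<2/3$ we have $\gamma(n)\geq\exp(n^{\alpha})$ for all large $n$.
\end{theorem}

As far as we know, a general exponent above $1/2$ is new even for the $p$-groups in this class. We deduce
Theorem~\ref{theorem_growth} from an estimate of the Shannon entropy $H$ of random walks.

\begin{theorem}\label{theorem_entropy}
Let $G$ be as in Theorem~\ref{theorem_growth}, and let $\nu$ be a symmetric probability measure whose support generates
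$G$. Then for every $\beta<1/2$ we have $H(\nu^{*n})\geq n^{\beta}$ for all large $n$.
\end{theorem}

The Grigorchuk group shows that $1/2$ cannot be increased here. Under the weakest form of branching we reach the three
conjectured thresholds.

\begin{theorem}\label{theorem_gap}
Let $G$ be a finitely generated contracting self-replicating weakly branch group, and let $\nu$ be a symmetric probability
measure whose support is a finite generating set. There exists $c>0$ such that for all large $n$
\[
\gamma(n)\geq\exp(c\sqrt n),\qquad \Fol(n)\geq\exp(cn),\qquad \nu^{*2n}(1)\leq\exp(-cn^{1/3}).
\]
\end{theorem}

The exponents come from the Schreier graphs. In the work of I.~Bondarenko \cite{bond}, which was our starting point,
contraction in an automaton group is used to bound the growth of its Schreier graphs from above. We go from the Schreier
graphs back to the group, and bound its growth from below. A random walk on a connected graph with $D$ vertices and
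bounded degree mixes in time about $D^2$ at worst. The action of $G$ on a level of the tree with $D$ vertices is a
permutation group of order $\exp(\Theta(D))$. We show that in time $D^{2+o(1)}$ the random walk acquires entropy of order
$D$ in this group (Theorem~\ref{theorem_mixing}).

The difficulty is that the sections of the walk at different vertices are driven by the same steps, so their entropies
need not add up. We can add independent randomness below different vertices, but only very rarely. The main step
(Lemma~\ref{lemma_amplify}) shows that this suffices. If a few random elements are separated by long pieces of the walk,
then the product has almost full entropy even after the long pieces are revealed. As these pieces are revealed, it does not
matter that they are shared between the vertices. In this way any polynomial bound on the mixing time yields a better one,
and the exponents converge to $2$.

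Several of our tools are borrowed. Random walks induced on vertex stabilizers were used in \cite{bar_virag,bkn} to bound
entropy from above. Conditioning on most steps of a walk is the point of view of noise sensitivity \cite{ben_bri}. Entropy
increments are used to get almost invariance in \cite{ersch_karl}. We estimate conditional entropy by counting collisions,
as in the leftover hash lemma \cite{ill}. The passage from entropy to growth follows \cite{ersch:drift}.

Theorems~\ref{theorem_growth} and \ref{theorem_entropy} are proved in Section~\ref{section_proof}, and
Theorem~\ref{theorem_gap} in Section~\ref{section_weak}. Section~\ref{section_examples} contains examples and the
questions that we leave open.

\section{Automaton groups and random walks}

We refer to \cite{self_sim_groups,branch} for the background on groups acting on rooted trees. All logarithms are natural.
The letter $C$ stands for constants, which may change from line to line.

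\vspace{0.2cm}\textbf{Self-similar groups.} Let $X$ be an alphabet with $d\geq2$ letters, and let $X^{*}$ be the rooted
tree of finite words, with levels $X^n$. Automorphisms act on the right. The \textit{section} $g|_v$ of $g$ at a vertex $v$
is defined by $(vw)^g=v^gw^{g|_v}$, so that
\[
(gh)|_v=g|_v\,h|_{v^g}.
\]
A group $G$ of automorphisms is \textit{self-similar} if it contains all sections of its elements. A self-similar group is
\textit{self-replicating} if for all $v,v'\in X$ and $g\in G$ there is $h\in G$ with $v^h=v'$ and $h|_v=g$. The same then
holds for $v,v'\in X^k$ and every $k$.

We write $G_n$ for the permutation group induced by $G$ on $X^n$, and use the same notation for subgroups of $G$. We have
$\log|G_n|\leq Cd^n$. An element of $G_{k+n}$ has sections in $G_n$ at the vertices of $X^k$.

\vspace{0.2cm}\textbf{Contraction.} A self-similar group is \textit{contracting} if there is a finite set, the nucleus,
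that contains all sufficiently deep sections of each element. From now on $G$ is finitely generated, contracting and
self-replicating. We fix a finite symmetric generating set $S\ni1$ which contains the nucleus and is closed under taking
sections, and denote the word length by $l$. Deep sections of a product of two generators lie in $S$. Applying this twice,
we get a number $m\geq3$, fixed for the rest of the paper, such that
\begin{equation}\label{eqn_contraction}
l(g|_u)\leq l(g)/4+1\quad\mbox{ for all } g\in G,\ u\in X^m.
\end{equation}
The \textit{Schreier graph} $\gr_n$ has vertex set $X^n$ and edges $\{v,v^s\}$ for $s\in S$. It is connected. The
\textit{F\o lner function} $\Fol(n)$ is the least size of a nonempty finite set $F\subset G$ with
$|Fs\setminus F|\leq|F|/n$ for all $s\in S$; it is infinite if there is no such set.

\vspace{0.2cm}\textbf{Branching.} Let $v*g$ be the automorphism that acts as $g$ on the subtree below $v$ and fixes all
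other vertices. For $v\in X^k$ put
\[
R^k=\{g\in G: v*g\in G\}.
\]
If $v^h=v'$, then $h^{-1}(v*g)h=v'*(h|_v^{-1}\,g\,h|_v)$. Hence $R^k$ is a normal subgroup that depends only on $k$. By
self-similarity $R^{k+1}\subset R^k$. The group $G$ is \textit{weakly branch} if every $R^k$ is nontrivial, and
\textit{branch} if every $R^k$ has finite index. It is \textit{weakly regular branch} if it has a nontrivial subgroup $K$
with $x*K\subset K$ for all $x\in X$. This is equivalent to $\bigcap_kR^k\neq1$.

We recall some standard facts. If $g$ moves a vertex $u$, then $g$ does not commute with any nontrivial $u*a$, and for all
$a,b$ we have the double commutator identity
\begin{equation}\label{eqn_double}
[[g,u*a],u*b]=u*[a,b].
\end{equation}
It follows that in a weakly branch group all $R^k$ are non-abelian, and that a nontrivial normal subgroup contains
$u*[R^{|u|},R^{|u|}]$ for all sufficiently deep vertices $u$. In particular, such a subgroup has trivial centralizer.

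\vspace{0.2cm}\textbf{Random walks.} A symmetric function $\mu:G_n\rightarrow[0,\infty)$ defines a continuous time random
walk $W_t$ on $G_n$, which starts at $1$ and jumps from $x$ to $xg$ at rate $\mu(g)$. For $f:G_n\rightarrow\mathbb{R}$ put
\[
\Dir_\mu(f)=\sum_{g}\mu(g)\,\|f(\cdot\,g)-f\|^2,
\]
where the norm is that of $\ell^2(G_n)$. We call the walk \textit{admissible} if
\[
\|f(\cdot\,s)-f\|^2\leq\Dir_\mu(f)\quad\mbox{ for all } f \mbox{ and all } s\in S.
\]
No upper bound on $\mu$ is imposed. The image of an admissible walk in $G_j$, $j\leq n$, is admissible.

\section{Proof of Theorems~\ref{theorem_growth} and \ref{theorem_entropy}}\label{section_proof}

Contraction is needed only in the first two lemmas. The first one says that a prescribed section can be produced by a path
that uses every vertex of the Schreier graph a bounded number of times.

\begin{lemma}\label{lemma_paths}
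There is a constant $C$ with the following property. For all $k\geq0$, $v,v'\in X^k$ and $s\in S$ there is a word $h$ over
$S$ such that $v^h=v'$, $h|_v=s$, and the path in $\gr_k$ that starts at $v$ and reads $h$ visits each vertex at most $C$
times.
\end{lemma}
\begin{proof}
Call a word \textit{$r$-narrow at $v$} if $l(p|_v)\leq r$ for each of its prefixes $p$. Choose $L\geq1$ such that for all
$u,u'\in X^m$ and $s\in S$ there is $g\in G$ with $u^g=u'$, $g|_u=s$ and $l(g)\leq L$. We claim that for some $r\geq L+2$
the equations $v^h=v'$, $h|_v=s$ always have an $r$-narrow solution. We can choose $r$ so that this holds for $k<m$.

Suppose it holds for $k$, and consider vertices $vu$ and $v'u'$ with $v,v'\in X^k$ and $u,u'\in X^m$. Write the element $g$
above as a product of $L$ generators. For each of them take a narrow word with this section, leading from $v$ to $v'$ for
the first generator and from $v'$ to $v'$ for the others. The concatenation $h$ takes $vu$ to $v'u'$, and
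$h|_{vu}=g|_u=s$. Its prefixes satisfy $l(p|_v)\leq L+r$, so $l(p|_{vu})\leq(L+r)/4+1\leq r$ by \eqref{eqn_contraction}.
This proves the claim.

In a shortest $r$-narrow solution the pairs $(v^p,p|_v)$ are distinct for distinct prefixes $p$, since otherwise we could
delete a subword. Hence every vertex is visited at most $\gamma(r)$ times.
\end{proof}

In particular, for every $g\in G$ and $v,v'\in X^k$ there is $h\in G$ with
\begin{equation}\label{eqn_lift}
v^h=v',\qquad h|_v=g,\qquad l(h)\leq Cd^k(l(g)+1).
\end{equation}

\begin{lemma}\label{lemma_K}
Suppose that $G$ is weakly regular branch, or that $G$ is weakly branch and $R^m$ contains a nontrivial finitely generated
normal subgroup of $G$. Then $G$ has a nontrivial normal subgroup $K$, acting trivially on $X$, such that $x*K\subset K$
for all $x\in X$, and for every $g\in K$ there is a constant $C_g$ with
\begin{equation}\label{eqn_linear}
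l(v*g)\leq C_g\,d^{|v|}\quad\mbox{ for all } v\in X^{*}.
\end{equation}
\end{lemma}
\begin{proof}
Let $R=\bigcap_kR^k$. We first show that $R\neq1$ also under the second assumption. Let $\Xi$ be a finite generating set of
the given normal subgroup, and fix $1\neq g_0\in[R^m,R^m]$. Take $1\neq g\in R^k$. If $g$ moves a vertex $u\in X^m$, then
$u*g_0\in R^k$ by \eqref{eqn_double}, so $g_0\in R^{k+m}$. Otherwise $g|_u\neq1$ for some $u\in X^m$, and
$[g|_u,\xi]\neq1$ for some $\xi\in\Xi$. Since $u*[g|_u,\xi]=[g,u*\xi]\in R^k$, the element $[g|_u,\xi]$ lies in $R^{k+m}$.
In both cases $R^{k+m}$ has a nontrivial element of length at most $l(g)/2+C$. Hence one finite subset of
$G\setminus\{1\}$ meets all the groups $R^k$. They decrease, so $R\neq1$.

Let $R'$ be the set of $g\in R$ satisfying \eqref{eqn_linear} for some $C_g$. It is a subgroup, it is normal by
\eqref{eqn_lift}, and $x*R'\subset R'$. To see that it is nontrivial, note that $R$ is non-abelian and take
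$\xi=[a,b]\neq1$ with $a,b\in R$. Let $u$ be a vertex of a level $j\geq3$ that is moved by $\xi$. For $v\in X^k$ choose
$\tilde a,\tilde b\in G$ of length $O(d^k)$ that fix $v$ and have sections $u*a$ and $u*b$ there. By \eqref{eqn_double},
\[
vu*\xi=[[v*\xi,\tilde a],\tilde b].
\]
Conjugation by an element of length $O(d^k)$ replaces $vu$ by any other vertex of its level. So the numbers
$L_k=\max_{v\in X^k}l(v*\xi)$ satisfy $L_{k+j}\leq4L_k+O(d^k)$. As $d^j>4$, we get $L_k=O(d^k)$ and $\xi\in R'$. Now let
$K$ be the kernel of the action of $R'$ on $X$.
\end{proof}

If $G$ is branch, then $R^m$ itself is finitely generated. Thus Lemma~\ref{lemma_K} applies to the groups of
Theorem~\ref{theorem_growth}, and we fix $K$ until the end of this section. Put $a_n=\log|K_n|$. Since $K_{n+1}$ contains
$K_n^X$, the sequence $a_n/d^n$ is non-decreasing. It is bounded, so
\[
a_n/d^n\nearrow\kappa\quad\mbox{ for some } 0<\kappa<\infty .
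\]
All orbits of $K$ on $X^n$ have the same size $o_n$. If $K$ acts nontrivially on $X^j$, then $o_{ij}\geq2^i$, and therefore
$o_n\rightarrow\infty$.

Let $Z$ be a random element of $G$, or of $G_N$ with $N\geq n$, and let $[Z]_n$ be its image in $G_n$. For a random variable
$\omega$ we define the \textit{defect}
\[
\Delta_n(Z\mid\omega)=a_n-H\bigl([Z]_n\bigm|[Z]_nK_n,\ \omega\bigr),
\]
and we omit $\omega$ if it is constant. The defect lies in $[0,a_n]$, is the average over $\omega$ of the defects of the
conditional laws, and vanishes when these laws are uniform on each coset of $K_n$. It has the following properties.
\begin{itemize}
\item[(D1)] $\Delta_n(Z\mid\omega)\leq\Delta_n(Z\mid\omega,\omega')\leq\Delta_n(Z\mid\omega)+H(\omega')$.
\item[(D2)] Multiplying $Z$ on either side by an element that is independent of $Z$ given $\omega$ does not increase the
defect.
\item[(D3)] If $(Z,\omega)=(Z',\omega')$ outside an event of probability $\delta$, then
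\[
\Delta_n(Z\mid\omega)\leq\Delta_n(Z'\mid\omega')+\delta a_n+1.
\]
\item[(D4)] $H([Z]_n\mid[Z]_{n-1},\omega)\geq a_n/2-\Delta_n(Z\mid\omega)$.
\end{itemize}
The first is a basic property of entropy. The next two follow from it by conditioning on the other factor and on the
exceptional event respectively. For the last one, note that $[Z]_{n-1}$ takes at most $|K_{n-1}|$ values once $[Z]_nK_n$ is
known, and $a_{n-1}\leq a_n/2$. By (D2), the defect of a random walk does not increase with time.

Theorems~\ref{theorem_growth} and \ref{theorem_entropy} will follow from the next statement.

\begin{theorem}\label{theorem_mixing}
For every $\theta>2$ we have $\Delta_n(W_{d^{\theta n}})=o(d^n)$ as $n\rightarrow\infty$, uniformly over all admissible
walks $W_t$ on $G_n$.
\end{theorem}

We need three facts about admissible walks.

\begin{lemma}\label{lemma_walks}
There is a constant $C$ such that the following holds for every $N$ and every admissible walk $W_t$ on $G_N$.
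\begin{itemize}
\item[\rm(a)] If $j\leq N$ and $t\geq C(j+1)d^{2j}$, then $\frac12\leq d^j\,\Prob(v^{W_t}=v')\leq\frac32$ for all
$v,v'\in X^j$.
\item[\rm(b)] For $g\in G$, the total variation distance between the laws of $gW_t$ and $W_t$ is at most
$C\,l(g)\sqrt{d^N/t}$.
\item[\rm(c)] Let $v\in X^k$, $k\leq N$, and let $\sigma(t)$ be the moment when the time spent by $v^{W}$ at $v$ exceeds
$t$. Then $\E\sigma(t)=d^kt$, and $t\mapsto W_{\sigma(Cd^kt)}|_v$ is an admissible walk on $G_{N-k}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Any two vertices of $\gr_j$ are joined by a simple path with fewer than $d^j$ edges. Hence a function $f$ on $X^j$ with
zero mean satisfies $\sum_vf(v)^2\leq d^{2j}\sum_{s,v}(f(v^s)-f(v))^2$. By admissibility the symmetric chain $v^{W_t}$ has
spectral gap at least $1/(2|S|d^{2j})$, which gives (a).

(b) Let $p_t$ be the law of $W_t$. The inequality $(a-b)(\log a-\log b)\geq4(\sqrt a-\sqrt b)^2$ gives
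$\frac{d}{dt}H(p_t)\geq\Dir_\mu(\sqrt{p_t})$. Since $H(p_t)\leq Cd^N$, there is $t'\leq t$ with
$\Dir_\mu(\sqrt{p_{t'}})\leq Cd^N/t$. The distance between the laws of $W_{t'}g^{-1}$ and $W_{t'}$ is at most
\[
\|\sqrt{p_{t'}}(\cdot\,g)-\sqrt{p_{t'}}\|\leq l(g)\sqrt{Cd^N/t}.
\]
We multiply both elements on the left by an independent copy of $W_{t-t'}$ and pass to inverses, using that $p_t$ is
symmetric.

(c) The formula for $\E\sigma(t)$ holds because $v$ has stationary probability $d^{-k}$. Let $A\subset G_N$ be the
stabilizer of $v$. The process $W_{\sigma(t)}$ is the trace of the walk on $A$. It is a symmetric random walk on $A$, and
its Dirichlet form at a function $f$ is $\Dir_\mu(\tilde f)$, where $\tilde f$ is the harmonic extension of $f$ to $G_N$.
For $s\in S$ let $h=s_1\ldots s_L$ be the word from Lemma~\ref{lemma_paths} with $v'=v$. Then $L\leq Cd^k$, and each coset
occurs at most $C$ times among the cosets $As_1\ldots s_{i-1}$. Therefore
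\[
\sum_{x\in A}(f(xh)-f(x))^2\leq L\sum_{i=1}^L\ \sum_{x\in As_1\ldots s_{i-1}}(\tilde f(xs_i)-\tilde f(x))^2
\leq C^2|S|\,d^k\,\Dir_\mu(\tilde f).
\]
Apply this to the functions that factor through the surjective homomorphism $A\rightarrow G_{N-k}$, $x\mapsto x|_v$.
\end{proof}

We now come to the main step, which we first carry out below a single vertex. Put
\[
c=\kappa/40,\qquad q=sd^s,
\]
where $s$ from now on denotes a large integer. For $b\in G_s^q$ and $y\in K_s^q$ let
\[
Z(b,y)=y_1b_1y_2b_2\ldots y_qb_q.
\]
The \textit{trajectory} of a letter $x\in X$ under $b$ is the sequence $(x^{b_1},x^{b_1b_2},\ldots,x^{b_1\ldots b_q})$. If
$b$ is random, we call a value of $b$ \textit{predictable} if, for some letter $x$, the trajectory of $x$ under this value
has probability at least $e^{-cq/8}$.

\begin{lemma}\label{lemma_collision}
Let $b$ be a random element of $G_s^q$ with arbitrary law, and let $y$ be uniform on $K_s^q$ and independent of $b$. Then
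\[
H(Z(b,y)\mid y)\geq\bigl(1-\Prob(b\mbox{ is predictable})\bigr)\,a_s-o(d^s)
\]
as $s\rightarrow\infty$, uniformly in the law of $b$.
\end{lemma}
\begin{proof}
Let $b'$ be an independent copy of $b$. Let $\chi$ be the probability that neither $b$ nor $b'$ is predictable and
$Z(b,y)=Z(b',y)$. If $p$ is the probability that $b$ is not predictable, then conditioning on this event and Jensen's
inequality give
\[
H(Z(b,y)\mid y)\geq-p\log(\chi/p^2)\geq-p\log\chi-1.
\]
So it is enough to prove that $\chi\leq\exp(-a_s+o(d^s))$.

Put $P_i=y_1b_1\ldots y_ib_i$, define $P'_i$ in the same way from $b'$, and let
\[
\pi_i=P'_iP_i^{-1},\qquad g_i=\pi_i\pi_{i-1}^{-1}=P'_{i-1}\,y_i\,(b'_ib_i^{-1})\,y_i^{-1}\,(P'_{i-1})^{-1}.
\]
As $K$ acts trivially on $X$, the action of these elements on $X$ does not depend on $y$. Fix $c'>0$ so small that
$\sum_{j\leq c'q}\binom qj d^j\leq e^{cq/16}$ for all $q$. Call the pair $(b,b')$ \textit{close} if some letter $x$ is moved
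by at most $c'q$ of the elements $g_i$. Then the sequence $x^{\pi_i}$ changes at most $c'q$ times. Since
$x^{P'_i}=(x^{\pi_i})^{P_i}$, this leaves at most $e^{cq/16}$ possible trajectories of $x$ under $b'$, once $b$ and $x$ are
given. Hence close pairs contribute at most $de^{-cq/16}$ to $\chi$.

Fix a pair that is not close, and let $t=\lfloor s/2\rfloor$. We claim that the group
$\Pi=\langle\pi_1,\ldots,\pi_{q-1}\rangle$ is very likely to have only large orbits on $X^t$. Take $z\in X^t$ with first
letter $x$, and an index $i<q$ such that $g_i$ moves $x$. Then $b'_ib_i^{-1}$ takes the letter $x_1=x^{P'_{i-1}}$ to a letter
$x_2\neq x_1$. Replace $y_i$ by $y_i\,(x_2*a)$ with $a$ uniform in $K_{s-1}$. This changes neither the law of $y_i$ nor its
action below $x_1$. The formula for $g_i$ now shows that, given $y_1,\ldots,y_{i-1}$, every value of $z^{g_i}$ has
probability at most $1/o_{t-1}$. So as long as fewer than $o_{t-1}/2$ different images of $z$ have appeared, each such
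index gives a new one with probability at least $1/2$. There are at least $c'q-1\geq2o_{t-1}$ such indices. By Hoeffding's
inequality, outside an event of probability $d^te^{-(c'q-1)/8}$ all orbits of $\Pi$ on $X^t$ have size at least
$o_{t-1}/2$.

Let $M=K_{s-t}^{X^t}$, a normal subgroup of $K_s$. Condition on the cosets $My_i$; they determine the orbits of $\Pi$ on
$X^t$. What remains random is a family of independent uniform variables $m_{i,w}\in K_{s-t}$, one for each $i$ and each
$w\in X^t$. The equality $Z(b,y)=Z(b',y)$ implies the $d^t$ equations
\[
Z(b,y)|_z=Z(b',y)|_z,\qquad z\in X^t.
\]
Each variable $m_{i,w}$ occurs exactly twice in this system: on the left side of the equation for the vertex $z$ with
$z^{P_{i-1}}=w$, and on the right side for the vertex $z'$ with $(z')^{P'_{i-1}}=w$. We regard it as an edge joining $z'$
to $z=(z')^{\pi_{i-1}}$. The components of the resulting graph are the orbits of $\Pi$.

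Choose a rooted spanning tree in each component, and list the non-root vertices so that children come before their parents.
The edge from a vertex to its parent is a variable that occurs once in the equation of this vertex and in no earlier
equation. So each listed equation holds with probability $1/|K_{s-t}|$, given the earlier ones. Altogether
\[
\chi\leq de^{-cq/16}+d^te^{-(c'q-1)/8}+\exp\bigl(-a_{s-t}\,d^t(1-2/o_{t-1})\bigr).
\]
It remains to note that $q/d^s\rightarrow\infty$, $o_{t-1}\rightarrow\infty$ and $a_{s-t}d^t=a_s-o(d^s)$.
\end{proof}

Call a random element $U\in G_n$ \textit{flat} if
\[
\Delta_n(U)\leq q^{-2}d^n\qquad\mbox{ and }\qquad\Prob(z^U=z')\geq\tfrac13d^{-n}\quad\mbox{ for all } z,z'\in X^n.
\]

\begin{lemma}\label{lemma_amplify}
There is a sequence $\varepsilon_s\rightarrow0$ with the following property. Let $k\geq0$ and $n=k+s$. Let
$U_1,\ldots,U_q$ and $(B_1,\omega_1),\ldots,(B_q,\omega_q)$ be independent, where $U_i\in G_n$ are flat, and $B_i\in G_n$
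satisfy
\begin{equation}\label{eqn_layer}
H([B_i]_{k+1}\mid[B_i]_k,\omega_i)\geq c\,d^{k+1}.
\end{equation}
Then the product $Z=U_1B_1\ldots U_qB_q$ satisfies
\[
\Delta_n(Z\mid U_1,\ldots,U_q,\omega_1,\ldots,\omega_q)\leq\varepsilon_sd^n.
\]
\end{lemma}
\begin{proof}
All estimates below are uniform in $k$. Let $M=K_s^{X^k}$, a normal subgroup of $G_n$ contained in $K_n$. Write
$U_i=Y_iT_i$, where $Y_i\in M$ and $T_i$ belongs to a fixed transversal. Let $\mathcal{F}$ consist of all $T_i$, $[B_i]_k$
and $\omega_i$. Given $\mathcal{F}$, the families $Y=(Y_i)$ and $B=(B_i)$ are independent.

For $v\in X^k$ let $v_i$ be the image of $v$ under $U_1B_1\ldots U_{i-1}B_{i-1}$. It is determined by $\mathcal{F}$, and
\[
Z|_v=Z(b^v,y^v),\qquad\mbox{ where }\quad y^v=(Y_i|_{v_i})_{i},\quad b^v=((T_iB_i)|_{v_i})_{i}.
\]
The families $y^v$ partition the coordinates of $Y$. Order $X^k$, and let $\mathcal{F}_v$ consist of $\mathcal{F}$, the
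coset $ZM$, and all $y^w$ and $Z|_w$ with $w<v$. The coset $ZM$ is a function of $\mathcal{F}$ and $B$, and $Z|_w$ is a
function of $\mathcal{F}$, $B$ and $y^w$. Hence, given $\mathcal{F}_v$, the family $(y^w)_{w\geq v}$ is independent of $B$,
and has the same law as given only $\mathcal{F}$ and $(y^w)_{w<v}$. By the chain rule,
\begin{equation}\label{eqn_chain}
H\bigl(Z\bigm|ZK_n,(U_i),(\omega_i)\bigr)\geq H(Z\mid ZM,\mathcal{F},Y)=\sum_{v\in X^k}H(Z|_v\mid\mathcal{F}_v,y^v).
\end{equation}
We want to apply Lemma~\ref{lemma_collision} to each term, conditionally on $\mathcal{F}_v$. For this we show that $y^v$ is
usually almost uniform and $b^v$ is rarely predictable.

\vspace{0.1cm}\textit{Uniformity.} Flatness gives $H(Y_i\mid T_i)\geq\log|M|-q^{-2}d^n$. Therefore
\[
\sum_{v\in X^k}\bigl(qa_s-H(y^v\mid\mathcal{F}_v)\bigr)=q\log|M|-H(Y\mid\mathcal{F})\leq d^n/q=d^k/s.
\]
By Pinsker's inequality, the total variation distance between the law of $y^v$ given $\mathcal{F}_v$ and the uniform law is
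at most $s^{-1/2}$ on average over $v$ and $\mathcal{F}_v$. So if we replace all these laws by the uniform one, the sum in
\eqref{eqn_chain} changes by at most $d^ks^{-1/2}\log|G_s|=o(d^n)$.

\vspace{0.1cm}\textit{Unpredictability.} The trajectory of a vertex $z=vx\in X^{k+1}$ is the sequence of its images under
$U_1B_1\ldots U_iB_i$, $1\leq i\leq q$. Given $\mathcal{F}$, it carries the same information as the trajectory of $x$ under
$b^v$. Let $J$ be the random set of those $z=vx$ whose actual trajectory has probability at least $e^{-cq/8}$ given
$\mathcal{F}_v$. Thus $b^v$ is predictable for its conditional law exactly when $vx\in J$ for some $x$. We claim that
\begin{equation}\label{eqn_J}
\E|J|=O(d^k/s).
\end{equation}

Order $X^{k+1}$. For $w\in X^{k+1}$ let $I_i(w)$ be minus the logarithm of the probability of the actual image $w^{B_i}$,
given $\omega_i$, $[B_i]_k$ and the images under $B_i$ of the earlier vertices. Then $\sum_w\E I_i(w)\geq cd^{k+1}$ by
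\eqref{eqn_layer}. Also $\E I_i(w)^2\leq d$, because there are only $d$ possible images. Put
\[
I(z)=\sum_{i=1}^qI_i\bigl(z^{U_1B_1\ldots B_{i-1}U_i}\bigr).
\]
Condition on $U_j$, $B_j$, $\omega_j$ for $j<i$. The argument of $I_i$ is then independent of $(B_i,\omega_i)$, and takes
each value with probability at least $\frac13d^{-k-1}$. So the $i$-th term has conditional mean at least $c/3$ and
conditional second moment at most $d$. Chebyshev's inequality gives
\begin{equation}\label{eqn_LLN}
\Prob(I(z)<cq/4)=O(1/q).
\end{equation}

Given $\mathcal{F}$ and $Y$, the actual value of the sequence $([B_i]_{k+1})_i$ has probability $\exp(-\sum_zI(z))$. Here
is another way to sample such a sequence from $\mathcal{F}$ and $Y$. Guess $Z\in G_n$ and $J\subset X^{k+1}$ uniformly at
random. This gives a guess for every $\mathcal{F}_v$. For each $z=vx$ in the guessed set, sample a trajectory from its law
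given the guessed $\mathcal{F}_v$. Then produce the images $w^{B_i}$ one after another, for $i=1,\ldots,q$. If $w$ is the
current position of a vertex from the guessed set, read the image from its trajectory. Otherwise sample it from the
conditional law that defines $I_i(w)$. Stop without output if the choices are inconsistent. This procedure returns the
actual sequence with probability at least
\[
|G_n|^{-1}\,2^{-d^{k+1}}\exp\Bigl(-\frac{cq}{8}|J|-\sum_{z\notin J}I(z)\Bigr).
\]
Relative entropy is non-negative, so comparing the two probabilities we get
\[
\E\sum_{z\in J}\Bigl(I(z)-\frac{cq}{8}\Bigr)\leq\log|G_n|+d^{k+1}=O(d^n).
\]
Each term on the left is at least $-cq/8$, and it is at least $cq/8$ unless $I(z)<cq/4$. Together with \eqref{eqn_LLN} this
gives $\E|J|=O(d^n/q)$, which is \eqref{eqn_J}.

\vspace{0.1cm}By Lemma~\ref{lemma_collision}, the sum in \eqref{eqn_chain} is at least
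\[
(d^k-\E|J|)\,a_s-o(d^n)=\kappa d^n-o(d^n)
\]
as $s\rightarrow\infty$. Since $a_n\leq\kappa d^n$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_mixing}]
Call an exponent $\theta$ \textit{good} if the conclusion holds for it. Any exponent larger than a good one is good.

First we check that $6$ is good. Fix $j$ and a set $F\subset K$ that maps bijectively onto $K_j$. Let
$Y=\prod_{v\in X^{n-j}}v*Y_v$, where the $Y_v$ are independent and uniform in $F$. Then
$\Delta_n(Y)\leq(\kappa-a_j/d^j)d^n$, and $l(Y)=O(d^{2n})$ by \eqref{eqn_linear}. By Lemma~\ref{lemma_walks}(b), for
$t=d^{6n}$ the laws of $YW_t$ and $W_t$ are at distance $o(1)$. Now apply (D2) and (D3), and let $j$ grow.

It remains to prove that
\begin{equation}\label{eqn_improve}
\mbox{if } \theta\in(2,6] \mbox{ is good, then } \theta'=\theta-(\theta-2)^2/10 \mbox{ is good,}
\end{equation}
since the iterates of this map starting at $6$ converge to $2$.

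\vspace{0.1cm}\textit{Parameters.} Let $\eta=(\theta-2)/2$ and $0<\varepsilon<\kappa/8$. Fix $s$ so large that
$\varepsilon_s\leq\varepsilon$ and $q\leq d^{(1+\eta)(s-1)}$, and put $\delta=q^{-2}/9$. Fix $j_0$ such that for all
$j\geq j_0$
\[
a_j\geq\kappa d^j/2,\qquad \delta d^j\geq1,\qquad \Delta_j(W_{d^{\theta j}})\leq\delta d^j\ \mbox{ for all admissible walks
on } G_j.
\]
Fix a set $F\subset K$ that maps bijectively onto $K_{j_0+s}$. The constants in $O(\cdot)$ below may depend on these
choices, but not on the walk or on its level.

Let $W_t$ be an admissible walk on $G_N$ with $N$ large. Put
\[
k=\Bigl\lfloor\frac{\eta N}{2+\eta}\Bigr\rfloor,\qquad n=N-k,
\]
so that $2k\leq\eta n$. Choose $n_0\equiv n \pmod{s-1}$ with $j_0\leq n_0<j_0+s$. We will assemble the walk from independent
pieces of two kinds.

\vspace{0.1cm}\textit{Long pieces.} Let $n_0<j\leq n$. By Lemma~\ref{lemma_walks}(c), for every $w\in X^k$ there is a
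stopping time $\sigma$ such that
\[
w^{W_\sigma}=w,\qquad \Delta_j(W_\sigma|_w)\leq\delta d^j,\qquad \E\sigma=Cd^{2k+\theta j}.
\]
Let $\zeta$ be an independent exponential time with mean $(\kappa/\delta)\,\E\sigma$. A \textit{long piece of level $j$} is
the element $V$ obtained by running the walk for time $\zeta$, and then for the time given by Lemma~\ref{lemma_walks}(a) for
the level $k+j$. Its law does not depend on $w$, and its mean duration is $O(Nd^{2k+\theta j})$. We claim that
\begin{equation}\label{eqn_long}
\mbox{for all } w,w'\in X^k, \mbox{ the element } [V|_w]_j \mbox{ is flat, conditionally on } w^V=w'.
\end{equation}

The condition on transition probabilities follows from Lemma~\ref{lemma_walks}(a). To bound the defect, note that
$\Prob(\zeta\leq\sigma)\leq\delta/\kappa$. As $\zeta$ has no memory, outside this event we have $W_\zeta=W_\sigma W'$ with
$W'$ independent of $W_\sigma$. The image of $w$ under $W_\sigma W'$ depends only on $W'$. So (D2) and (D3) give
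\[
\Delta_j\bigl(W_\zeta|_w\bigm|w^{W_\zeta}\bigr)\leq\delta d^j+(\delta/\kappa)a_j+1\leq3\delta d^j.
\]
By Lemma~\ref{lemma_walks}(a), conditioning on $w^V=w'$ multiplies the probability of each value of $w^{W_\zeta}$ by at most
$3$. Given this value, it does not change the law of $W_\zeta$, and the two parts of the piece remain independent. By (D1)
and (D2), the defect in \eqref{eqn_long} is at most $9\delta d^j=q^{-2}d^j$, as claimed.

\vspace{0.1cm}\textit{Short pieces.} By \eqref{eqn_linear} and Lemma~\ref{lemma_walks}(b), there is a time
$t_0=O(d^{2k+N})$ such that
\[
\sum_{x\in G_N}\ \min_{y\in F}\,\Prob\bigl(W_{t_0}=(w*y)x\bigr)\geq\frac12\qquad\mbox{ for all } w\in X^k.
\]
Hence $W_{t_0}$ can be sampled as follows. Choose $w\in X^k$ uniformly and toss a fair coin. Sample an element $x$ from a
suitable law, which depends on $w$ and on the coin. On tails return $x$. On heads return $(w*y)x$, where $y$ is uniform in
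$F$ and independent of everything else. We call $y$ an \textit{insertion at $w$}.

A \textit{short piece} $V$ is the product of $d^k$ independent samples of this kind, followed by a run of the walk for the
time given by Lemma~\ref{lemma_walks}(a) for the level $k$. Its duration is $O(d^{4k+n})$. Let $\omega$ consist of all the
random choices in $V$ except the values of the insertions. Insertions act trivially on $X^k$, so $\omega$ determines how
every vertex of $X^k$ moves.

Follow a vertex $w\in X^k$ through the piece. The probability that some insertion is made at its current position is
$1-(1-\frac12d^{-k})^{d^k}\geq1/3$. Conditionally on $w^V=w'$ it is at least $1/9$, by Lemma~\ref{lemma_walks}(a). When this
happens, $[V|_w]_{n_0}$ is uniform on a coset of $K_{n_0}$ given $\omega$. By (D4), for all $w,w'\in X^k$,
\begin{equation}\label{eqn_short}
H\bigl([V|_w]_{n_0}\bigm|[V|_w]_{n_0-1},\omega\bigr)\geq\frac{a_{n_0}}{18}\geq c\,d^{n_0}\quad\mbox{ conditionally on }
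w^V=w'.
\end{equation}

\vspace{0.1cm}\textit{Blocks.} A \textit{block of level $n_0$} is a short piece. For $j=n_0+(s-1),n_0+2(s-1),\ldots,n$, a
\textit{block of level $j$} is a product $V_1Z_1\ldots V_qZ_q$ of independent factors, where the $V_i$ are long pieces of
level $j$ and the $Z_i$ are blocks of level $j-s+1$. Let $Z$ be a block of level $n$. It is a sample of $W_\tau$, where the
total duration $\tau$ is a random time independent of the walk. Let $\Omega$ consist of all the random choices in $Z$,
including the durations, except the values of the insertions.

Fix $v\in X^k$ and condition on its positions between consecutive pieces. The pieces remain independent, and each of them is
conditioned only on taking one given vertex $w$ to another given vertex $w'$. For each block consider its section at the
current position of $v$, and let $\omega$ be the part of $\Omega$ that belongs to this block. We show by induction that for
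a block of level $j>n_0$ this section has defect $\Delta_j(\,\cdot\mid\omega)\leq\varepsilon d^j$. This is the conclusion of
Lemma~\ref{lemma_amplify} applied in $G_j$, so we check its assumptions. Flatness is \eqref{eqn_long}. Condition
\eqref{eqn_layer} is \eqref{eqn_short} for the blocks of level $n_0$. For the blocks of a level $i>n_0$ it follows from the
induction hypothesis and (D4), since $a_i/2-\varepsilon d^i\geq\kappa d^i/8\geq cd^i$. In particular,
\[
H(Z|_v\mid\Omega)\geq a_n-\varepsilon d^n\quad\mbox{ for every } v\in X^k.
\]

Given $\Omega$, each insertion enters exactly one of the sections $Z|_v$, so these sections are independent. The coset
$ZK_N$ is determined by $\Omega$. Hence
\begin{equation}\label{eqn_total_defect}
\Delta_N(W_\tau\mid\tau)\leq\Delta_N(Z\mid\Omega)\leq a_N-d^k(a_n-\varepsilon d^n)=(\varepsilon+o(1))\,d^N.
\end{equation}

\vspace{0.1cm}\textit{Duration.} The block $Z$ contains at most $q\,d^{(1+\eta)(n-j)}$ long pieces of level $j$, and at most
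$d^{(1+\eta)n}$ short pieces. Since $1+\eta<\theta=2+2\eta$ and $2k\leq\eta n$,
\[
\E\tau=O\bigl(Nd^{2k+\theta n}+d^{4k+(2+\eta)n}\bigr)=O\bigl(Nd^{2k+\theta n}\bigr).
\]
As $\eta\leq2$, we have
\[
2k+\theta n=\theta N-2\eta k\leq\bigl(\theta-(\theta-2)^2/8\bigr)N+O(1).
\]
So for large $N$ we have $\tau\leq d^{\theta'N}$ with probability at least $1/2$. The defect does not increase with time,
and \eqref{eqn_total_defect} gives $\Delta_N(W_{d^{\theta'N}})\leq(2\varepsilon+o(1))d^N$. Since $\varepsilon$ was
arbitrary, \eqref{eqn_improve} is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_entropy}]
We may assume that $H(\nu)$ is finite. Every element of $S$ is a product of elements from the support of $\nu$. Hence there
is a constant $C$ such that the image of $C\nu$ defines an admissible walk $W_t$ on every $G_n$. Choose $\theta$ with
$2<\theta<1/\beta$ (we may assume $\beta>0$), and let $t=d^{\theta n}$. By Theorem~\ref{theorem_mixing},
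\[
H(W_t)\geq a_n-\Delta_n(W_t)=(\kappa-o(1))\,d^n.
\]
The element $W_t$ is the image of a product of $P$ independent samples of $\nu$, where $P$ is a Poisson variable with mean
$Ct$. The function $j\mapsto H(\nu^{*j})$ is non-decreasing and subadditive, so
\[
H(W_t)\leq H(P)+\E H(\nu^{*P})\leq O(n)+2H(\nu^{*\lceil Ct\rceil}).
\]
Using monotonicity once more, we see that $H(\nu^{*j})$ is bounded below by a positive multiple of $j^{1/\theta}$ for all
large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_growth}]
Let $\nu$ be uniform on $S$. For large $r$ put $\lambda=\log\gamma(r)\geq1$ and $t=\lfloor r^2/\lambda\rfloor$. Let $g$ have
law $\nu^{*t}$, and write $H=H(g)$. The Varopoulos--Carne inequality \cite{carne},
\[
\nu^{*t}(x)\leq2\exp(-l(x)^2/2t)\quad\mbox{ for all } x\in G,
\]
gives $\E\,l(g)^2\leq2t(H+1)$. So the variable $J=\lceil l(g)/r\rceil$ has mean at most $1+\sqrt{2(H+1)/\lambda}$. Given $J$,
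the element $g$ takes at most $\gamma(Jr)\leq e^{\lambda J}$ values, and $H(J)\leq1+\E J$. Therefore
\[
H\leq1+(\lambda+1)\Bigl(1+\sqrt{2(H+1)/\lambda}\Bigr),
\]
which implies $H\leq C\lambda$. Since $\lambda=O(r)$, the number $t$ tends to infinity with $r$, and
Theorem~\ref{theorem_entropy} gives $C\lambda\geq(r^2/2\lambda)^\beta$. Thus $\log\gamma(r)$ is at least a positive multiple
of $r^{2\beta/(1+\beta)}$. This exponent tends to $2/3$ as $\beta\rightarrow1/2$.
\end{proof}

\section{Weakly branch groups}\label{section_weak}

Theorem~\ref{theorem_gap} does not need the entropy estimate. All three bounds follow from one statement about chains of
subgroups.

\begin{lemma}\label{lemma_chain}
If $G$ is weakly branch, then there is a constant $C$ such that for every $r\geq1$ there are elements $\xi_1,\ldots,\xi_r$
of length at most $Cr$ with $\xi_j\notin\langle\xi_1,\ldots,\xi_{j-1}\rangle$ for all $j$.
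\end{lemma}
\begin{proof}
Take $1\neq\xi\in R^m$. If the normal closure of $\xi$ in $G$ is finitely generated, then Lemma~\ref{lemma_K} applies. We
fix $1\neq g\in K$ and take the elements $v*g$ for $r$ distinct vertices $v\in X^k$, where $d^{k-1}<r\leq d^k$.

Otherwise we use an argument of J.~Milnor \cite{milnor}. Let $A_j$ be the subgroup generated by the conjugates
$h^{-1}\xi h$ with $l(h)\leq j$. If $A_j=A_{j-1}$, then this subgroup is normal and finitely generated, which we have
excluded. So we can take for $\xi_j$ one of the generators of $A_j$ that lies outside $A_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_gap}]
The $2^r$ products $\xi_1^{e_1}\ldots\xi_r^{e_r}$ with $e_j\in\{0,1\}$ are distinct. Hence $\gamma(Cr^2)\geq2^r$, which is
the first bound.

For the second one we use an entropy form of the hypercube argument from \cite{ersch:iso}. Let $|Fs\setminus F|\leq|F|/n$ for
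all $s\in S$, and let $x$ be uniform in $F$. Apply Lemma~\ref{lemma_chain} with $r=\lfloor n/2C\rfloor$. Then
$\Prob(x\xi_j\in F)\geq1/2$ for all $j$. Put $N_j=\langle\xi_1,\ldots,\xi_j\rangle$ and condition on the coset $xN_j$.
Suppose that the most likely value of $xN_{j-1}$ has probability $1-p$. Then the entropy of $xN_{j-1}$ is at least
$-\log(1-p)\geq p$. On the other hand, $x$ and $x\xi_j$ cannot both lie in the most likely coset, so $x\xi_j\in F$ has
probability at most $2p$. Averaging, we get $H(xN_{j-1}\mid xN_j)\geq1/4$. Therefore
\[
\log|F|=H(x)\geq\sum_{j=1}^rH(xN_{j-1}\mid xN_j)\geq r/4.
\]

The second bound means that the boundary of every large finite set $F$ has size at least a constant times $|F|/\log|F|$.
This isoperimetric inequality implies the third bound (see \cite[Section~14]{woess}).
\end{proof}

\section{Examples}\label{section_examples}

\textbf{The Grigorchuk group.} This group is contracting, self-replicating and branch. N.~Matte Bon embedded it into the
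topological full group of a subshift of linear complexity \cite{mb:full}, and his entropy estimate for such groups
\cite{mb:liouville} gives $H(\nu^{*n})\leq n^{1/2+o(1)}$ for finitely supported symmetric $\nu$. Hence the exponent $1/2$
in Theorem~\ref{theorem_entropy} cannot be increased, and the exponent $2$ in Theorem~\ref{theorem_mixing} cannot be
decreased.

\vspace{0.2cm}\noindent\textbf{Groups on the ternary tree.} Let $a$ permute the first letter cyclically. The
Fabrykowski--Gupta group, the Gupta--Sidki group and the Bartholdi--Grigorchuk group are generated by $a$ and an element $b$
that fixes the first level and has sections
\[
(a,1,b),\qquad (a,a^{-1},b),\qquad (a,a,b)
\]
respectively. All three are contracting and self-replicating. The first two are branch, and the third is weakly regular
branch \cite{parabolic}. By Theorem~\ref{theorem_growth}, each of them has growth at least $\exp(n^{2/3-o(1)})$. For the
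first group this improves the lower bound of \cite{bar_pochon}.

\vspace{0.2cm}\noindent\textbf{Iterated monodromy groups.} The iterated monodromy group of a post-critically finite rational
function is contracting and self-replicating \cite{self_sim_groups}. Thus it satisfies the Gap Conjecture whenever it is
weakly branch, whatever the degree and the monodromy group of the function. For example, the group of $z^2+i$ has
intermediate growth \cite{bux_perez} and is branch \cite{gss}, so its growth is at least $\exp(n^{2/3-o(1)})$.

\vspace{0.2cm}\noindent\textbf{Other automaton groups.} We do not know whether $2/3$ is the best exponent in
Theorem~\ref{theorem_growth}. The Grigorchuk group shows that it cannot be raised above $0.7674\ldots$. The branching
assumption cannot simply be dropped, because the adding machine generates a contracting self-replicating group isomorphic
to $\mathbb{Z}$. Does the bound $\exp(n^{2/3-o(1)})$ hold for every finitely generated contracting group that is not
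virtually nilpotent? In another direction, the groups generated by polynomial automata and the Hanoi Towers groups have the
weak contraction property of \cite{bond}. Does Lemma~\ref{lemma_paths} hold for self-replicating weakly contracting groups,
with the constant $C$ replaced by $d^{o(k)}$?

\end{document}
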